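\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\def\IR{{\mathbb R}}
\def\IC{{\mathbb C}}
\def\IZ{{\mathbb Z}}
\def\ve{\varepsilon}
\def\df{{\rm def}}
\def\Ad{{\rm Ad}}
\def\Int{{\rm Int}}
\def\fs{{\mathfrak s}}
\def\fa{{\mathfrak a}}
\def\fv{{\mathfrak v}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE \bf On the Obstructions to Ulam Stability}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

A $\delta$-representation of a group $\Gamma$ is a map $\mu:\Gamma\to U(d)$ such that
\[
\|\mu(xy)-\mu(x)\mu(y)\|\le\delta\quad\mbox{for all }x,y\in\Gamma,
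\]
where $\|\ \|$ is the operator norm. Let $D(\mu)$ be the uniform distance from $\mu$ to ${\rm Hom}(\Gamma,U(d))$. Let $F^{(d)}_\Gamma(\delta)$ be the supremum of $D(\mu)$ over the $d$-dimensional $\delta$-representations with $\mu(e)=1$, and put $F^{fd}_\Gamma=\sup_dF_\Gamma^{(d)}$. Burger, Ozawa and Thom \cite{BOT} call $\Gamma$ Ulam stable if $F^{fd}_\Gamma(\delta)\to0$ as $\delta\to0$, and strongly Ulam stable if the same holds with all Hilbert spaces allowed. They ask which groups have these properties. For the strong property there is now an answer: amenable groups have it by Kazhdan's theorem \cite{Kaz}, and the converse for countable groups is the subject of the recent preprint \cite{OA}.

In finite dimension, the known results point towards bounded cohomology. A non-trivial quasimorphism prevents Ulam stability \cite{BOT}, and stability in dimension one is equivalent to a condition on $H^2_b(\Gamma,\IR)$ \cite{GLMR}. Ulam stability has been proved for many higher rank lattices by Glebsky, Lubotzky, Monod and Rangarajan \cite{GLMR}, and for lamplighters and Thompson's group $F$ by Fournier-Facio and Rangarajan \cite{FR}. Both works take the proof of a vanishing theorem for bounded cohomology with separable dual coefficients and redo it in an asymptotic cohomology theory built on ultraproducts. Whether the vanishing of $H^2_b$ by itself implies stability is a question going back to Monod \cite[Problem F]{Mon}.

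In this paper we show that the obstructions to Ulam stability are of exactly two kinds. The first is a bounded cohomology class. The second is non-abelian, and it can be present when $H^2_b$ vanishes. This rests on a structure theorem whose constants depend neither on the group nor on the dimension.

\begin{theorem}\label{thm:structure}
Let $\Gamma$ be a countable group and $\mu:\Gamma\to U(d)$ a $\delta$-representation, with $0<\delta\le10^{-3}$. There are closed subgroups $H\lhd K\le U(d)$ and a map $\nu:\Gamma\to K$ with $\|\mu-\nu\|\le18\delta$ such that:
\begin{itemize}
\item[{\rm(1)}] $\nu$ induces a homomorphism $\Gamma\to K/H$;
\item[{\rm(2)}] every element of $K$ is within $45\delta$ of $\nu(\Gamma)$;
\item[{\rm(3)}] $H$ is topologically generated by elements within $24\delta$ of $1$, and either $H$ is abelian or its identity component is non-abelian;
\item[{\rm(4)}] $H$ is trivial if and only if $D(\mu)\le\frac12$.
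\end{itemize}
\end{theorem}

We call $H$ the holonomy group. The two cases in (3) lead to the following conditions on $\Gamma$, where $0<\ve\le1$ and $\Gamma_0$ ranges over all subgroups of finite index.
\begin{itemize}
\item[$(A_\ve)$] If $\pi:\Gamma_0\to U(d)$ satisfies $\pi(x)\pi(y)=e^{i\omega(x,y)}\pi(xy)$ with $\omega$ real and $\|\omega\|_\infty\le\ve$, then the cocycle $\omega$ is trivial in $H^2_b(\Gamma_0,\IR)$.
\item[$(S_\ve)$] If $\fs$ is a compact simple Lie algebra and $\pi:\Gamma_0\to\Int(\fs)\subset U(\fs_\IC)$ is an $\ve$-representation whose image is $\ve$-dense in $\Int(\fs)$, then $D(\pi)\le\frac12$.
\end{itemize}

\begin{theorem}\label{thm:criterion}
A countable group $\Gamma$ is Ulam stable if and only if it satisfies $(A_\ve)$ and $(S_\ve)$ for some $\ve$. In that case
\[
F^{fd}_\Gamma(\delta)\le18\,\delta\qquad\mbox{for all }\delta\le10^{-3}\ve .
\]
\end{theorem}

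Condition $(A_\ve)$ holds as soon as $H^2_b$ vanishes with finite dimensional unitary coefficients. Our main result says that $(S_\ve)$ does not follow from such vanishing, so that the question above has a negative answer.

\begin{theorem}\label{thm:example}
There is a simple group $\Gamma$ such that $H^2_b(\Gamma,E)=0$ for every separable dual Banach $\Gamma$-module $E$, and yet
\[
F^{(3)}_\Gamma(\delta)=2\qquad\mbox{for all }\delta>0 .
\]
There is also a countable simple group with $F^{(3)}_\Gamma(\delta)=2$ for all $\delta>0$ and with $H^2_b(\Gamma,E)=0$ for every finite dimensional $E$.
\end{theorem}

In the positive direction, the criterion gives a new class of stable groups.

\begin{theorem}\label{thm:law}
Every group which satisfies a law is Ulam stable. In fact, for every non-trivial word $w$ there is $\delta_w>0$ such that $F^{fd}_\Gamma(\delta)\le18\delta$ for all $\delta\le\delta_w$ and all groups $\Gamma$ satisfying the law $w$.
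\end{theorem}

This covers all groups of finite exponent. Among them are the free Burnside groups of large odd exponent, which are not amenable \cite{Ad}.

Our results have two limitations. The first group in Theorem \ref{thm:example} is uncountable, and we do not know whether a countable group with $H^2_b(\Gamma,E)=0$ for \emph{all} unitary representations $E$ must be Ulam stable. We also do not settle the question of \cite{BOT} on the stability of all higher rank lattices.

The proof of Theorem \ref{thm:structure} is a non-abelian version of the description, due to Burger and Monod \cite{BM}, of $H^2_b$ by cocycles on a boundary. It is given in Sections 2 and 3. Theorems \ref{thm:criterion} and \ref{thm:law} are proved in Section 4. Section 5, which can be read independently, contains the proof of Theorem \ref{thm:example}.

\section{Cocycles and small unitaries: definitions and lemmas}

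In Sections 2 and 3 the group $\Gamma$ is countable. A $\Gamma$-space is a standard measure space with a non-singular action. All maps are measurable and all identities hold almost everywhere. A cocycle on a $\Gamma$-space $Y$ is a map $c:\Gamma\times Y\to U(d)$ with $c(gh,y)=c(g,hy)c(h,y)$.

If $Y$ is amenable in the sense of Zimmer, there is a conditional expectation $E:L^\infty(\Gamma\times Y)\to L^\infty(Y)$ which is equivariant for the action $g(x,y)=(xg^{-1},gy)$; see \cite{BM}. We apply it entrywise to matrices. Amenability passes to subgroups and to products with other $\Gamma$-spaces.

The next lemma transfers the theorems of Kazhdan and Johnson to amenable actions. The averaging is that of \cite[Thm.~3.2]{BOT}, where it is credited to Shtern.

\begin{lemma}\label{lem:amenable}
Let $Y$ be an amenable $\Gamma$-space.
\begin{itemize}
\item[{\rm(1)}] If $\mu$ is a $\delta$-representation with $\delta\le10^{-2}$, there is a cocycle $c$ on $Y$ with $\|c(g,y)-\mu(g)\|\le2\delta$.
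\item[{\rm(2)}] If $c,c'$ are cocycles with $\|c-c'\|\le\ve<1$, there is $T:Y\to M_d(\IC)$ with $\|T-1\|\le\ve$ and $T(gy)=c(g,y)T(y)c'(g,y)^{-1}$. The unitary part of $T$ satisfies the same identity and is within $2\ve$ of $1$.
\end{itemize}
\end{lemma}

\begin{proof}
(1): Suppose that $c:\Gamma\times Y\to U(d)$ satisfies the cocycle identity up to $\ve\le10^{-2}$. Then
\[
F_g(x,y)=c(xg^{-1},gy)^*\,c(x,y)
\]
is an exact cocycle on $\Gamma\times Y$, and it is within $\ve$ of $c(g,y)$. Put $c'(g,\cdot)=E(F_g)$ and $e_g=F_g-c'(g,\cdot)$. Then $E(e_g)=0$ and $\|e_g\|\le2\ve$, and
\[
c'(gh,\cdot)-c'(g,h\,\cdot)c'(h,\cdot)=E\big((e_g\circ h)\,e_h\big),\qquad 1-c'(g,\cdot)^*c'(g,\cdot)=E(e_g^*e_g).
\]
Both right hand sides have norm at most $4\ve^2$. So the unitary part of $c'$ is within $\ve+4\ve^2$ of $c$ and satisfies the cocycle identity up to $16\ve^2$. Start with $c(g,y)=\mu(g)$ and iterate. The sequence converges to a cocycle, and the total displacement is less than $2\delta$.

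(2): Take $T=E\big((x,y)\mapsto c(x,y)^*c'(x,y)\big)$.
\end{proof}

We use two results from ergodic theory. Let $B$ be the Poisson boundary of a symmetric probability measure whose support generates $\Gamma$.

\begin{theorem}[{\cite[Thm.~2.7]{BF}}]\label{thm:BF}
The $\Gamma$-space $B$ is amenable and ergodic. Let $c$ be a cocycle on $B$ with values in the isometries of a separable metric space $M$. Then every $f:B\times B\to M$ with $f(g\xi,g\eta)=c(g,\xi)f(\xi,\eta)$ is independent of $\eta$.
\end{theorem}

Applying this in each variable, we see that an equivariant map from $B\times B$ to a finite dimensional unitary $\Gamma$-module is constant. By inducing the module, the same holds for every subgroup of finite index.

\begin{theorem}[Mackey, Zimmer \cite{Zim}]\label{thm:range}
Let $c:\Gamma\times Y\to U(d)$ be a cocycle on an ergodic $\Gamma$-space. There are a closed subgroup $L\le U(d)$ and $\varphi:Y\to U(d)$ such that $c'(g,y)=\varphi(gy)^{-1}c(g,y)\varphi(y)$ lies in $L$, and such that the action $g(y,l)=(gy,c'(g,y)l)$ on $Y\times L$ is ergodic.
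\end{theorem}

The last lemma is a variant of the classical argument of Bieberbach and Frobenius. Call $h\in U(d)$ \emph{small} if $\|h-1\|\le\frac14$. Lie subalgebras of ${\mathfrak u}(d)$ carry the Hilbert--Schmidt inner product, so that
\begin{equation}\label{eq:Ad}
\|\Ad\,k-\Ad\,k'\|\le2\|k-k'\| .
\end{equation}

\begin{lemma}\label{lem:small}
{\rm(1)} A small element which normalizes a semisimple subalgebra $\fv\subset{\mathfrak u}(d)$ acts on it by an inner automorphism.

{\rm(2)} Let $H\le U(d)$ be closed and topologically generated by small elements. If its identity component $H^0$ is abelian, then $H$ is abelian.
\end{lemma}

\begin{proof}
(1): The eigenvalues of $\Ad\,h$ have arguments in $(-\frac\pi3,\frac\pi3)$. Hence $\log\Ad\,h$ is a derivation of $\fv$, and all derivations of $\fv$ are inner.

(2): A small $h\in H$ acts on the torus $H^0$ by an integral matrix of finite order whose eigenvalues are within $\frac12$ of $1$. A root of unity other than $1$ has a Galois conjugate $z$ with $|z-1|\ge1$. So $h$ centralizes $H^0$. Thus the centre of $H$ has finite index, and $[H,H]$ is finite by Schur's theorem.

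Let $a,b\in H$ be small, and put $b_0=b$ and $b_{j+1}=ab_ja^{-1}b_j^{-1}$. Then $\|b_{j+1}-1\|\le\frac12\|b_j-1\|$, so $b_j=1$ for large $j$. Suppose that $a$ commutes with $b_{j+1}$, that is, with $b_jab_j^{-1}$. For each spectral projection $p$ of $a$, the projections $p$ and $b_jpb_j^{-1}$ then commute and are at distance less than $1$. They are therefore equal, and $a$ commutes with $b_j$. By descending induction $a$ commutes with $b$.
\end{proof}

\section{The holonomy group}

Fix a $\delta$-representation $\mu:\Gamma\to U(d)$ with $0<\delta\le10^{-3}$. By Lemma \ref{lem:amenable}(1) there is a cocycle $c$ on $B$ within $2\delta$ of $\mu$. Apply Lemma \ref{lem:amenable}(2) to the cocycles $c(g,\xi)$ and $c(g,\eta)$ on $B\times B$. Let $u(\xi,\eta)$ be the unitary part of $\frac12\big(T(\xi,\eta)+T(\eta,\xi)^*\big)$. Then $\|u-1\|\le8\delta$ and
\begin{equation}\label{eq:conn}
u(g\xi,g\eta)=c(g,\xi)\,u(\xi,\eta)\,c(g,\eta)^{-1},\qquad u(\eta,\xi)=u(\xi,\eta)^{-1}.
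\end{equation}
One may think of $c$ as an equivariant bundle over $B$, and of $u$ as an invariant parallel transport between any two fibres.

Take $L,\varphi,c'$ from Theorem \ref{thm:range}, and put
\[
u'(\xi,\eta)=\varphi(\xi)^{-1}u(\xi,\eta)\varphi(\eta),\qquad w'(\xi,\eta,\zeta)=u'(\xi,\eta)u'(\eta,\zeta)u'(\zeta,\xi).
\]
The pair $(c',u')$ satisfies (\ref{eq:conn}), and $\|w'-1\|\le24\delta$.

\begin{lemma}\label{lem:range}
The map $u'$ takes its values in a closed group $K'\ge L$, and every element of $K'$ is within $24\delta$ of $L$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:BF} applies to $f(\xi,\eta)=u'(\xi,\eta)L\in U(d)/L$, so $f$ depends only on $\xi$. The function $(\xi,l)\mapsto l^{-1}f(\xi)$ on $B\times L$ is invariant, hence constant. Thus $f$ is a constant $nL$ fixed by $L$, which means that $n$ normalizes $L$. The second identity in (\ref{eq:conn}) gives $n^2\in L$. So $K'=L\cup nL$ is a group. Finally, the coset $nL=n^3L$ contains the values of $w'$.
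\end{proof}

Let $H'$ be the smallest closed normal subgroup of $K'$ which contains the essential range of $w'$. By Fubini's theorem we can choose $\xi_0\in B$ such that $\varphi(\xi_0)$ is in the essential range of $\varphi$, and such that for almost all $\xi,\eta$
\[
u(\xi,\xi_0)=u(\xi_0,\xi)^{-1},\quad\|u(\xi_0,\xi)-1\|\le8\delta,\quad u'(\xi_0,\xi)\in K',\quad w'(\xi_0,\xi,\eta)\in H'.
\]
Define $K=\varphi(\xi_0)K'\varphi(\xi_0)^{-1}$ and $H=\varphi(\xi_0)H'\varphi(\xi_0)^{-1}$, and put
\[
c_1(g,\xi)=u(\xi_0,g\xi)\,c(g,\xi)\,u(\xi,\xi_0),\qquad u_1(\xi,\eta)=u(\xi_0,\xi)\,u(\xi,\eta)\,u(\eta,\xi_0).
\]
Then $c_1$ is a cocycle with values in $K$ which is within $18\delta$ of $\mu$. The map $u_1$ has values in $H$, and $(c_1,u_1)$ satisfies (\ref{eq:conn}). For each $g$ choose $\nu(g)$ in the essential range of $c_1(g,\cdot)$. Then
\begin{equation}\label{eq:nu}
\|\nu-\mu\|\le18\delta,\qquad\|\nu-c_1\|\le36\delta,\qquad\|\nu(xy)-\nu(x)\nu(y)\|\le55\delta .
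\end{equation}

\begin{proposition}\label{prop:flat}
Let $\tau$ be a finite dimensional unitary representation of $K$ with $\|\tau(k)-\tau(k')\|\le2\|k-k'\|$, and let $\Gamma_0\le\Gamma$ have finite index. If $D(\tau\circ\nu|_{\Gamma_0})\le\frac12$, then $\tau$ is trivial on $H$.
\end{proposition}

\begin{proof}
By (\ref{eq:nu}) there is a representation $\rho$ of $\Gamma_0$ at distance less than $1$ from the cocycle $\tau\circ c_1$. Lemma \ref{lem:amenable}(2) gives a unitary valued map $\psi$ on $B$ with $\psi(g\xi)=\tau(c_1(g,\xi))\psi(\xi)\rho(g)^{-1}$ for $g\in\Gamma_0$. The map
\[
(\xi,\eta)\longmapsto\psi(\xi)^{-1}\,\tau(u_1(\xi,\eta))\,\psi(\eta)
\]
is equivariant for conjugation by $\rho$. So it is a constant $z$, and $z=z^{-1}$ by (\ref{eq:conn}).

Now $u_1(\xi,\eta)u_1(\eta,\zeta)u_1(\zeta,\xi)$ is conjugate in $K$ to $\varphi(\xi_0)w'(\xi,\eta,\zeta)\varphi(\xi_0)^{-1}$. Its image under $\tau$ is therefore within $48\delta$ of $1$. This image is also conjugate to $z^3=z$, whose square is $1$. Hence $z=1$. So the kernel of $\tau$ contains the essential range of $\varphi(\xi_0)w'\varphi(\xi_0)^{-1}$, and with it $H$.
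\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
(1): Since $u_1$ has values in $H$, (\ref{eq:conn}) shows that $c_1(g,\xi)H$ does not depend on $\xi$. It is then equal to $\nu(g)H$, and the cocycle identity makes it a homomorphism.

(2): Let $l\in L$ and $\ve>0$. The set $A=\{\xi:\|\varphi(\xi)-\varphi(\xi_0)\|<\ve\}$ has positive measure. Let $V$ be the $\ve$-ball around $1$ in $L$. By ergodicity, some $g$ moves a part of $A\times V$ of positive measure into $A\times lV$. For the corresponding $\xi$ we have $\|c'(g,\xi)-l\|\le2\ve$, and so
\[
\|\mu(g)-\varphi(\xi_0)\,l\,\varphi(\xi_0)^{-1}\|\le2\delta+4\ve .
\]
Take $4\ve=\delta$ and use Lemma \ref{lem:range} and (\ref{eq:nu}).

(3): This follows from $\|w'-1\|\le24\delta$ and Lemma \ref{lem:small}(2).

(4): If $H$ is trivial, then $\nu$ is a representation. The converse is Proposition \ref{prop:flat} with $\tau$ the inclusion of $K$ in $U(d)$.
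\end{proof}

\section{A criterion for Ulam stability, and groups with a law}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose first that $\Gamma$ is Ulam stable. Induction of maps from a subgroup of finite index preserves finite dimensionality. Hence \cite[Lemma 2.4 and Prop.~2.5]{BOT} give $F^{fd}_{\Gamma_0}\le16F^{fd}_\Gamma$ for all such subgroups $\Gamma_0$. So there is $\ve\le\frac14$ such that every finite dimensional $\ve$-representation $\pi$ of any $\Gamma_0$ is within $\frac14$ of a representation $\rho$. This implies $(S_\ve)$.

If $\pi$ is as in $(A_\ve)$, put $a(x)=\pi(x)\rho(x)^{-1}$. Then
\[
a(x)\cdot\rho(x)a(y)\rho(x)^{-1}=e^{i\omega(x,y)}a(xy).
\]
For unitaries $a,a'$ within $\frac12$ of $1$ we have ${\rm Tr}\log(aa')={\rm Tr}\log a+{\rm Tr}\log a'$, because the difference is continuous and lies in $2\pi i\IZ$. Therefore $\omega$ is the coboundary of the bounded function $\frac1{id}{\rm Tr}\log a$.

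Conversely, assume $(A_\ve)$ and $(S_\ve)$. Let $\mu$ be a $\delta$-representation with $0<\delta\le10^{-3}\ve$, and let $K,H,\nu$ be as in Section 3. We have to show that $H$ is trivial.

\medskip\noindent
\emph{Step 1: $H$ is abelian.} If not, the derived algebra $\fv$ of the Lie algebra of $H$ is non-zero and semisimple, by Theorem \ref{thm:structure}(3). Let $K_0\lhd K$ consist of the elements which act on $\fv$ by inner automorphisms. By Lemma \ref{lem:small}(1), $K_0$ contains all small elements of $K$. So it is open and contains $H$. Thus $\Gamma_0=\nu^{-1}(K_0)$ is a subgroup of finite index.

Let $\fs$ be a simple ideal of $\fv$. By (\ref{eq:Ad}) and (\ref{eq:nu}), the map $\Ad\circ\nu:\Gamma_0\to\Int(\fs)$ is a $110\delta$-representation. Every $h\in H^0$ is within $45\delta$ of some $\nu(g)$, and then $g\in\Gamma_0$ because $h^{-1}\nu(g)$ is small. As $H^0$ maps onto $\Int(\fs)$, the image of $\Gamma_0$ is $90\delta$-dense.

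So $(S_\ve)$ applies to each $\fs$. Taking the orthogonal sum, we get $D(\tau\circ\nu|_{\Gamma_0})\le\frac12$ for the adjoint representation $\tau$ of $K$ on $\fv_\IC$. By Proposition \ref{prop:flat}, $H$ acts trivially on $\fv$, which is absurd.

\medskip\noindent
\emph{Step 2: $H$ is trivial.} Let $\fa$ be the real span of the projections onto the weight spaces of $H$. The group $\Gamma$ permutes these projections through its homomorphism to $K/H$. We can write
\[
\nu(x)\nu(y)=e^{i\Omega(x,y)}\nu(xy),\qquad\Omega(x,y)\in\fa,\qquad\|\Omega\|\le56\delta .
\]
Associativity and the smallness of $\Omega$ show that $\Omega$ is a $2$-cocycle with values in $\fa$.

Let $\Gamma_0$ now be the kernel of the action on $\fa$. Condition $(A_\ve)$, applied on each weight space, says that $\Omega$ is trivial in $H^2_b(\Gamma_0,\fa)$. Restriction to a subgroup of finite index is injective in bounded cohomology. So there is a bounded map $\beta:\Gamma\to\fa$ with
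\[
\Omega(x,y)=\beta(x)+x\beta(y)-\beta(xy).
\]

We need a bound on $\beta$ which is independent of the index. For $x\in\Gamma_0$ we have $\|2\beta(x)-\beta(x^2)\|\le\|\Omega\|$, and taking suprema gives $\|\beta(x)\|\le\|\Omega\|$. Hence $\beta$ varies by at most $2\|\Omega\|$ on each coset of $\Gamma_0$. Let $m$ be the average of $\beta(r)$ over a set of coset representatives $r$. Averaging $\beta(g)=\Omega(g,r)+\beta(gr)-g\beta(r)$ gives
\[
\|\beta(g)-(m-gm)\|\le3\|\Omega\| .
\]
Subtracting $m-gm$ from $\beta$, we may thus assume that $\|\beta\|\le168\delta$. Now $e^{-i\beta}\nu$ is a representation, so $D(\mu)\le186\delta\le\frac12$. By Theorem \ref{thm:structure}(4), $H$ is trivial.
\end{proof}

\begin{remark}
The papers \cite{GLMR,FR} study a formally stronger property: stability, with a linear estimate, for all unitarily invariant submultiplicative norms. For countable groups it is equivalent to Ulam stability. Indeed, such a norm dominates the operator norm. The estimates of Lemma \ref{lem:amenable} hold for it with the same proof, since the unitary part of a matrix is a closest unitary in every unitarily invariant norm. So if $\mu$ has defect $\delta$ in this norm, the map $\nu$ of Section 3 is within $18\delta$ of $\mu$ in this norm. We have just seen that $\nu$ is a representation when $\Gamma$ is Ulam stable and $\delta$ is small.
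\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:law}]
By compactness of $U(d)^\Gamma$ we may assume that $\Gamma$ is countable.

Calegari \cite{Cal} proved that stable commutator length vanishes in a group with a law. Equivalently, every quasimorphism of such a group is at bounded distance from a homomorphism. Let $\omega$ be a bounded real $2$-cocycle on $\Gamma_0\le\Gamma$. The central extension of $\Gamma_0$ by $\IR$ defined by $\omega$ satisfies the law $[w,x]$, where $x$ is a new variable. On this extension $\omega$ is the coboundary of a quasimorphism, hence of a bounded function. Inflation along a surjection is injective on $H^2_b$, so $[\omega]=0$. Thus $(A_\ve)$ holds for every $\ve$.

Let $w$ have length $\ell$. The number
\[
\theta=\max\{\|w(s_1,\dots,s_k)-1\|:\ s_j\in SO(3)\}
\]
is positive, because $SO(3)$ contains free groups of every finite rank. Suppose that $\pi:\Gamma_0\to\Int(\fs)$ is an $\ve$-representation with $\ve$-dense image. Approximating $s_j\in\Int(\fs)$ by values of $\pi$ and using the law, we get $\|w(s_1,\dots,s_k)-1\|\le4\ell\ve$. But $\fs$ contains a copy of ${\mathfrak{su}}(2)$, on which a subgroup of $\Int(\fs)$ acts as $SO(3)$. Hence $\theta\le4\ell\ve$. So $(S_\ve)$ holds vacuously for $\ve<\theta/4\ell$, and Theorem \ref{thm:criterion} applies.
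\end{proof}

\section{A non-Ulam stable group with vanishing $H^2_b$}

The group in Theorem \ref{thm:example} is the automorphism group of a homogeneous tree with a connection whose curvature sits at the branch points. Homogeneous trivalent tree structures were studied by Cameron \cite{Cam}, and our group is a relative of the kaleidoscopic groups of Duchesne, Monod and Wesolek \cite{DMW}. For the use of connections to produce almost homomorphisms in negative curvature, see \cite{BV}. The computation of bounded cohomology by means of germs follows Monod and Nariman \cite{MN}.

Let $\Lambda=\bigoplus_{n\ge1}SO(3)$, as an abstract group. Let $W\subset\Lambda$ consist of $1$ and, for each $n$, of the rotations by the angle $1/n$ in the $n$-th summand. The set $W$ is symmetric and invariant under conjugation. It generates $\Lambda$, and it is compact in the product topology.

Recall from \cite{Bou} that every class in $H^2_b(G,\IR)$ has a unique \emph{homogeneous} representative $\omega$, that is, one with $\omega(g^m,g^n)=0$ for all $g,m,n$. It is the coboundary of a homogeneous quasimorphism on a central extension of $G$. Hence it is invariant under simultaneous conjugation and satisfies $\omega(a^{-1},b^{-1})=-\omega(a,b)$.

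Any two rotations are inverted by the half-turn about a line perpendicular to both axes. So any pair $(a,b)$ in $\Lambda$ is conjugate to $(a^{-1},b^{-1})$, and therefore
\begin{equation}\label{eq:Lambda}
H^2_b(\Lambda,\IR)=0 .
\end{equation}

A \emph{tree structure} on a set $X$ makes each finite subset the set of leaves of a finite trivalent tree, compatibly with passing to subsets. It is determined by the relation $xy|zt$, which says that $x,y,z,t$ are distinct and that the paths $[x,y]$ and $[z,t]$ are disjoint.

\begin{definition}
A \emph{configuration} is a set $X$ with a tree structure and a map $u:X\times X\to\Lambda$, such that $u(x,x)=1$, $u(y,x)=u(x,y)^{-1}$, and
\begin{itemize}
\item[(C1)] $u(x,y)u(y,z)u(z,x)\in W$ for all $x,y,z$;
\item[(C2)] $u(x,z)u(z,y)=u(x,t)u(t,y)$ whenever $xy|zt$.
\end{itemize}
A triple is \emph{flat} if the product in (C1) is $1$. An \emph{embedding} $h:X\to X'$ consists of an injection preserving the tree structure, also written $h$, and a map $\lambda_h:X\to\Lambda$ with
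\[
u'(hx,hy)=\lambda_h(x)\,u(x,y)\,\lambda_h(y)^{-1}.
\]
Embeddings are composed by the rule $\lambda_{hk}(x)=\lambda_h(kx)\lambda_k(x)$.
\end{definition}

Given $o\in X$, the isomorphism with $\lambda(x)=u(o,x)$ allows us to assume that $u(o,\cdot)=1$. We then say that $X$ is \emph{rooted} at $o$. In rooted form, (C1) and (C2) are equivalent to
\begin{equation}\label{eq:rooted}
u(x,y)\in W\ \mbox{ for all }x,y,\qquad u(x,z)=u(y,z)\ \mbox{ whenever }xy|zo .
\end{equation}
Indeed, (\ref{eq:rooted}) consists of the instances which involve $o$. Three other points can be named so that $xy|zo$, and the product in (C1) is then $u(x,y)$. For four other points with $xy|zt$, we have either $xy|zo$ and $xy|to$, or $zt|xo$ and $zt|yo$. In both cases (C2) follows from (\ref{eq:rooted}).

So a finite rooted configuration is a rooted binary tree in which the two edges descending from each branch vertex carry labels $w$ and $w^{-1}$, with $w\in W$ arbitrary. The value $u(x,y)$ is the label pointing towards $x$ at the vertex where the paths from $o$ to $x$ and to $y$ separate.

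For distinct $x,y,z$, the set
\[
C(x;y,z)=\{x\}\cup\{t:\ xt|yz\}
\]
is called a \emph{branch}. It is \emph{flat} if the triple is. The three branches determined by a triple partition $X$.

\begin{lemma}\label{lem:fraisse}
There is a configuration $X$ which contains a copy of every finite configuration and uncountably many pairwise disjoint branches, and in which every isomorphism between finite subconfigurations extends to an automorphism.
\end{lemma}

\begin{proof}
We first show that two configurations $X_1,X_2$ can be amalgamated over a common non-empty subconfiguration $X_0$. Root all three at a point of $X_0$.

Suppose that they are finite. Each $X_i$ is obtained by attaching labelled subtrees at new vertices on the edges of the tree of $X_0$. Along every edge, place first the new vertices of $X_1$ and then those of $X_2$, keeping all labels. If $X_0$ is a point, join the two trees at a new vertex with label $1$. The general case follows by compactness, since $W$ is compact and the conditions (\ref{eq:rooted}) are closed.

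The rest is the usual construction of Fra\"\i ss\'e and J\'onsson. Start with a comb rooted at $o$, with $u=1$, whose teeth are indexed by an uncountable ordered set and end in pairs of leaves $x_i,x_i'$. The branches $C(x_i;x_i',o)$ are pairwise disjoint in every extension. Amalgamate all finite configurations to it.

By amalgamation, any isomorphism between subconfigurations of a configuration $Z$ extends, in a larger configuration, to one whose domain and range contain $Z$. By transfinite induction this can be done for a whole set of isomorphisms at once. Perform this step countably many times, each time for all finite isomorphisms and all extensions already obtained, and take the union.
\end{proof}

Fix such an $X$, rooted at $o$, and let $\Gamma={\rm Aut}(X)$. Every finite extension of a finite subconfiguration can be realized inside $X$. In particular we can always attach a new leaf to a prescribed edge with a prescribed label. This gives the following facts.
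\begin{itemize}
\item[(a)] The branches containing a given point form a filter basis, and distinct points lie in disjoint branches. We say that something holds \emph{near} $x$ if it holds on a branch containing $x$.
\item[(b)] The complement of $C(x;y,z)$ lies in a flat branch $C(y;x,s)$, where $xs|yz$.
\item[(c)] Every branch contains a flat branch and is contained in one. As $\Gamma$ is transitive on flat triples, any branch can be moved into any other.
\end{itemize}
An element $h\in\Gamma$ \emph{fixes $x$ strictly} if $hx=x$ and $\lambda_h(x)=1$. It is \emph{supported} in a set if it fixes all other points strictly. Elements with disjoint supports commute.

\begin{lemma}\label{lem:mu}
The map $\mu:\Gamma\to\Lambda$, $\mu(h)=\lambda_h(o)$, is surjective, and $\mu(hk)\in W\mu(h)\mu(k)$. In particular its $n$-th coordinate $\mu_n$ is a $\frac1n$-representation of $\Gamma$ onto $SO(3)$.
\end{lemma}

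\begin{proof}
Every element of $\Lambda$ defines an automorphism of $\{o\}$, which extends to $X$. Next, $u(hx,ho)=\lambda_h(x)\lambda_h(o)^{-1}$, and so $\mu(hk)=u(hko,ho)\,\mu(h)\mu(k)$. Now use (\ref{eq:rooted}).
\end{proof}

\begin{lemma}\label{lem:cut}
Let $h\in\Gamma$ fix $x$ strictly, and let $C$ be a branch containing $x$.
\begin{itemize}
\item[{\rm(1)}] If $hC=C$, then the map $h_C$ which equals $h$ on $C$ and the identity elsewhere belongs to $\Gamma$.
\item[{\rm(2)}] In any case, some element supported in $C$ agrees with $h$ near $x$.
\end{itemize}
\end{lemma}

\begin{proof}
(1): In the tree of any finite set, the points of $C$ are separated from the others by one edge. So $h_C$ preserves the tree structure. For $s\in C$, the element $\alpha(s)=u(s,t)u(t,x)$ does not depend on $t\notin C$, by (C2). Applying $h$ gives $\alpha(hs)=\lambda_h(s)\alpha(s)$. Hence $u(hs,t)=\lambda_h(s)u(s,t)$ for $s\in C$ and $t\notin C$, as required.

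(2): Write $C=C(x;y,z)$. Choose $s$ with $xs|ab$ for all distinct $a,b\in\{y,z,h^{-1}y,h^{-1}z\}$. Then $s$ and $hs$ lie in $C$. For $t\in\{y,z\}$, (C2) gives
\[
u(hs,t)u(t,x)=\lambda_h(s)\,u(s,h^{-1}t)u(h^{-1}t,x)=\lambda_h(s)\,u(s,t)u(t,x).
\]
So there is an isomorphism $\{x,y,z,s\}\to\{x,y,z,hs\}$ which fixes $x,y,z$ strictly. Extend it to $k\in\Gamma$. By (1) we may assume that $k$ is supported in $C$. The branch $C'=C(x;s,y)=C(x;s,h^{-1}y)$ lies in $C$ and satisfies $hC'=C(x;hs,y)=kC'$. Then $k\,(k^{-1}h)_{C'}$ is supported in $C$ and agrees with $h$ on $C'$.
\end{proof}

\begin{proposition}\label{prop:vanish}
$H^2_b(\Gamma,\IR)=0$.
\end{proposition}

\begin{proof}
Let $N$ be the group of elements which are the identity near $o$.

\medskip\noindent
\emph{Step 1: $H^2_b(N,\IR)=0$.} By (a) and (b), a finitely generated subgroup of $N$ is supported in a flat branch $C(y;o,s)$. As the triple is flat, some $h\in\Gamma$ fixes $o$ strictly and interchanges $y$ and $s$. With $C=C(o;y,s)$, the element $h\,h_C^{-1}$ lies in $N$ and moves $C(y;o,s)$ off itself. Thus every finitely generated subgroup of $N$ commutes with one of its conjugates. By a theorem of Fournier-Facio and Lodha \cite{FL}, this implies $H^2_b(N,\IR)=0$.

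\medskip\noindent
\emph{Step 2: orbits of germs.} Let $Y_p$ be the set of tuples $(h_0N,\dots,h_pN)$ for which the points $x_i=h_io$ are distinct. Such a tuple defines a configuration on $\{0,\dots,p\}$, with the tree structure of the $x_i$ and with
\[
u_{ij}=\mu(h_i)^{-1}\,u(x_i,x_j)\,\mu(h_j).
\]
This configuration is invariant under $\Gamma$, and every configuration on $\{0,\dots,p\}$ occurs.

It also determines the orbit. Suppose that $(h_iN)$ and $(h_i'N)$ define the same configuration. By homogeneity we may assume that each $h_i'h_i^{-1}$ fixes $x_i$ strictly. Choose disjoint branches $C_i\ni x_i$. By Lemma \ref{lem:cut}(2) there are elements $k_i$ supported in $C_i$ which agree with $h_i'h_i^{-1}$ near $x_i$. Their product carries the first tuple to the second.

\medskip\noindent
\emph{Step 3: the complex $\ell^\infty(Y_\bullet)^\Gamma$ is exact in degree $2$.} By Step 2, a cocycle is a bounded function $f$ on three-point configurations whose coboundary vanishes on all four-point configurations. Restricted to flat triples, $f$ is a bounded $2$-cocycle of $\Lambda$ in the variables $u_{01},u_{12}$. By (\ref{eq:Lambda}) we may subtract a coboundary and assume that $f$ vanishes on flat triples.

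Given a triple $(x,y,z)$ and $a\in\Lambda$, add a point $x'$ with $xx'|yz$ and
\[
u(x',x)=a,\qquad u(x',y)=a\,u(x,y),\qquad u(x',z)=a\,u(x,z).
\]
This is a configuration in which the triples containing both $x$ and $x'$ are flat. The cocycle identity for $(x,x',y,z)$ gives $f(x',y,z)=f(x,y,z)$, and the same argument applies to the other two variables. So $f$ depends only on the conjugacy class of $w=u(x,y)u(y,z)u(z,x)$; write it as $f[w]$.

The cocycle identity for $(x,y,x',z)$ gives $f(y,x',z)=-f(x,y,z)$, that is, $f[w^{-1}]=-f[w]$. But $w^{-1}$ is conjugate to $w$. Hence $f=0$.

\medskip\noindent
\emph{Step 4: conclusion.} The complex $0\to\IR\to\ell^\infty(Y_0)\to\ell^\infty(Y_1)\to\cdots$ has a contracting homotopy of norm one. It is given by the limit in the first variable along an ultrafilter on $Y_0$ for which the base point leaves every finite set. So the double complex of bounded cochains of $\Gamma$ with values in $\ell^\infty(Y_\bullet)$ gives a spectral sequence
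\[
E_1^{p,q}=H^q_b(\Gamma,\ell^\infty(Y_p))\ \Longrightarrow\ H_b^{p+q}(\Gamma,\IR).
\]
We have $E_1^{0,2}=H^2_b(N,\IR)=0$ by Shapiro's lemma and Step 1, and $E_2^{2,0}=0$ by Step 3. Finally $E_1^{1,1}=0$. Indeed, a bounded cocycle $\Gamma\times Y_1\to\IR$ restricts to a bounded homomorphism, hence to zero, on each stabilizer. It is therefore the coboundary of a bounded function on $Y_1$.
\end{proof}

\begin{proposition}\label{prop:simple}
The group $\Gamma$ is simple, and every homomorphism from $\Gamma$ to a separable metrizable group is trivial.
\end{proposition}

\begin{proof}
Let $\Gamma'$ be the subgroup generated by the elements supported in branches. By Lemma \ref{lem:cut}(2) and (b), it contains every element which fixes some point strictly. So it contains the stabilizers of the action $h(x,a)=(hx,\lambda_h(x)a)$ on $X\times\Lambda$.

For distinct $o,y,t$ there is an $h$ which fixes $t$ strictly, with $ho=y$ and $\lambda_h(o)=u(y,t)$. As $t$ varies, $u(y,t)$ takes every value in $W$. Since $W$ contains $1$ and generates $\Lambda$, the group $\Gamma'$ is transitive on $X\times\Lambda$. Hence $\Gamma'=\Gamma$.

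Next we use Anderson's trick \cite{And}. Let $h$ be supported in $C=C(x;y,z)$. Choose flat triples $(x,s,y)$ and $(z,s',y)$ with $ys|xz$ and $zs'|xy$. Then $E=C(x;s,y)$ contains the disjoint branches $C$ and $C(z;s',y)$. Some $t\in\Gamma$ maps the first triple to the second and fixes $y$ strictly. By Lemma \ref{lem:cut}(2), we can modify $t$ outside $E$ so that it is the identity near $y$.

As $tE\subset E\setminus C$, the sets $t^nC$, $n\ge0$, are pairwise disjoint. The product $k=\prod_{n\ge0}t^nht^{-n}$ belongs to $\Gamma$, because it agrees with a finite product on each finite set. We have $h=[k,t]$, and by (a) and (b) the elements $k$ and $t$ are supported in a common branch. So $\Gamma$ is generated by commutators of pairs supported in a common branch.

Let $g\neq1$ belong to a normal subgroup $M$. If $g$ fixed all points, then $\lambda_g$ would be a constant commuting with $W$. As $\Lambda$ has trivial centre, this is impossible. So by (a), $g$ moves some branch off itself. For $a,b$ supported in that branch, $[a,b]=[[a,g],b]\in M$. By (c) and the previous paragraph, $M=\Gamma$.

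Finally, let $\pi$ be a homomorphism to a separable metrizable group. By Lemma \ref{lem:fraisse} and (c), there are uncountably many non-commuting pairs $(a_i,b_i)$ with pairwise disjoint supports. Some $(\pi(a_i),\pi(b_i))$ lies in the closure of the set of the others. Since $a_i$ commutes with $b_j$ for $j\ne i$, we get $\pi([a_i,b_i])=1$. So $\pi$ is not injective, and hence it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
The isometry group of a separable Banach space is separable and metrizable in the strong topology. So by Proposition \ref{prop:simple}, $\Gamma$ acts trivially on every separable dual module $E$. Let $\omega$ be a bounded $2$-cocycle with values in $E$. For $v$ in the predual, Proposition \ref{prop:vanish} shows that $\langle\omega,v\rangle$ has a bounded primitive. This primitive is unique, hence linear in $v$, and has norm at most $\|\omega\|\,\|v\|$. These primitives define a bounded primitive of $\omega$. Thus $H^2_b(\Gamma,E)=0$.

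The only representation of $\Gamma$ in $U(3)$ is the trivial one, and $\mu_n$ takes a half-turn as a value. So $D(\mu_n)=2$, which gives $F^{(3)}_\Gamma(\delta)=2$ for all $\delta>0$.

It remains to find a countable example. Let $a,b\in\Gamma$ and $m\ge1$. Some finitely generated subgroup containing $a$ and $b$ has the property that all its homogeneous bounded cocycles satisfy $|\omega(a,b)|\le\|\omega\|/m$. Otherwise a pointwise limit would be a non-zero homogeneous bounded cocycle on $\Gamma$. Hence every countable subgroup $G$ lies in a countable subgroup $G^+$ such that:
\begin{itemize}
\item every homogeneous bounded cocycle on $G^+$ vanishes on $G$;
\item the normal closure in $G^+$ of any non-trivial element of $G$ contains $G$.
\end{itemize}

Let $G_0$ be a countable subgroup which contains an infinite sequence of the pairs $(a_i,b_i)$ and, for each $n$, an element which $\mu_n$ maps to a half-turn. Put $G_{j+1}=G_j^+$ and $G=\bigcup_jG_j$. Then $G$ is countable and simple, and $H^2_b(G,\IR)=0$.

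In a faithful linear representation of $G$, the commutants of $\{a_1,\dots,a_j\}$ form a strictly decreasing sequence of subspaces, as the elements $b_j$ show. So every finite dimensional representation of $G$ is trivial. It follows that $H^2_b(G,E)=0$ for all finite dimensional $E$, and that $D(\mu_n|_G)=2$ for all $n$.
\end{proof}

\end{document}
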